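\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Rays}{\mathcal{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Ek}{E_\kappa}
\newcommand{\s}{{\underline{s}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title{Squeezing Connected Sets in Exponential Parameter Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 37F10; Secondary 30D05}

\begin{abstract}
We prove that every non-hyperbolic (``queer'') stable component of the family
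$z\mapsto \exp(z)+\kappa$ is bounded, as proposed by Rempe and Schleicher. This
follows from a Strong Squeezing Lemma: a connected set without attracting or
parabolic parameters consists, outside a set of universally bounded diameter,
of points on parameter rays. We deduce that all fibers are compact, and that no
parameter ray accumulates at infinity or on a parameter ray. We also prove that
fibers are trivial whenever the singular orbit is not dominated by a certain
geometric sequence. In consequence, the bifurcation locus is locally connected
at a residual set of its points. Density of hyperbolicity remains open.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The maps $\Ek(z)=\exp(z)+\kappa$ have a single singular value $\kappa$, and their
parameter plane is the transcendental counterpart of the plane of the Mandelbrot
set. Write
\[ z_n=z_n(\kappa):=\Ek^n(\kappa)\qquad(n\ge 0) \]
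for the singular orbit. The \emph{bifurcation locus} $\B$ is the set where the
entire functions $z_n$ fail to form a normal family, and the components of
$\C\setminus\B$ are the \emph{stable components}. A stable component is
\emph{hyperbolic} if its maps have an attracting cycle, and \emph{queer}
otherwise. Conjecturally, queer components do not exist.

Rempe and Schleicher \cite{RS1} proved that $\B$ is connected. Their main tool is
the Squeezing Lemma, which classifies the curves to infinity that avoid
indifferent parameters. It shows that a queer component contains no curve to
infinity. They suggested that a stronger form of the lemma should show that
queer components are bounded \cite[Sections 1 and 8]{RS1}. Our first result
confirms this, with uniform bounds.

\begin{thm}[Queer Components are Bounded]\label{thm:queer}
There is a universal constant $R_0$ such that every queer component $U$ satisfies
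$\diam U\le R_0$. If $U$ contains a parameter $\kappa$ with $\re\kappa\ge R_0$, then
$\diam U\le 3e^{-\re\kappa/2}$.
\end{thm}

To state the underlying result, let $\Rays\subset\B$ be the union of all
\emph{parameter rays}. These are curves of parameters whose singular orbit tends
to infinity; their endpoints are not counted as part of $\Rays$. We also need some
terms from \cite{RS2}. A \emph{separation line} is a Jordan arc that tends to
$\infty$ in both directions and consists of attracting parameters and finitely
many parabolic ones. It \emph{separates} two points if they lie in different
components of its complement. The \emph{extended fiber} of $\kappa$ is the set of
parameters that no separation line separates from $\kappa$. For
$\kappa\notin\Rays$, the \emph{fiber} of $\kappa$ is the extended fiber with $\Rays$
removed, and it is \emph{trivial} if it equals $\{\kappa\}$. The conjecture that all
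fibers are trivial \cite[Conjecture 8]{RS2} is the analog of local connectivity
of the Mandelbrot set.

\begin{thm}[Strong Squeezing Lemma]\label{thm:squeezing}
There is a universal constant $R_0$ with the following property. Let $A\subset\C$ be
a connected set containing no attracting and at most one parabolic parameter, or
let $A$ be the extended fiber of a non-attracting parameter. Then
\[ \diam(A\setminus\Rays)\le R_0 . \]
If $A\setminus\Rays$ contains a parameter $\kappa$ with $\re\kappa\ge R_0$, then
$\diam(A\setminus\Rays)\le 3e^{-\re\kappa/2}$.
\end{thm}

The set $A$ need not be closed or path-connected, and it may contain irrationally
indifferent parameters. Theorem \ref{thm:queer} is a special case, because queer
components contain no attracting, parabolic or escaping parameters.

It is known that a parameter ray cannot land at infinity. The next theorem shows
that it cannot even accumulate there. It also excludes a configuration that was
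left open in \cite[Section 2]{RS2}, in which one ray accumulates on another.

\begin{thm}[Fibers and Ends of Rays]\label{thm:ends}
Every fiber is compact. The accumulation set of every parameter ray, taken in the
Riemann sphere, is a compact subset of $\C\setminus\Rays$.
\end{thm}

Our method also applies in bounded parts of the parameter plane, whenever the
singular orbit makes large excursions. There it gives a rigidity theorem.

\begin{thm}[Rigidity for Large Singular Orbits]\label{thm:rigid}
There is a universal constant $M$ with the following property. If
$\kappa\notin\Rays$ and the sequence $z_n(\kappa)/M^n$ is unbounded, then $\kappa\in\B$
and the fiber of $\kappa$ is trivial. These parameters form a residual subset of $\B$.
\end{thm}

Nothing is assumed about the orbit between its excursions; in particular, the
singular value may be recurrent. Finally, we obtain a local counterpart to the
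connectivity of $\B$. We call $\B$ \emph{locally connected at $\kappa$} if $\kappa$ has
arbitrarily small connected neighborhoods in $\B$. This fails at every point of
$\Rays$ \cite[Theorem 5]{RS2}, and the question was left open there at all other
points.

\begin{thm}[Local Connectivity and Landing]\label{thm:lc}
Suppose that $\kappa\in\B\setminus\Rays$ has a trivial fiber. Then $\B$ is locally
connected at $\kappa$, and every parameter ray that accumulates at $\kappa$ lands
there. In particular, $\B$ is locally connected at a residual set of its points.

Furthermore, the parameter ray at address $\s=s_1s_2\dots$ lands whenever
$s_n/M^n$ is unbounded.
\end{thm}

The idea of the proofs is as follows. Suppose that $z_n$ is much larger than all
earlier points of the orbit. We show that $w=z_n(\kappa)$ is then a coordinate on a
large piece of parameter space. In this coordinate, the $w$-plane is crossed by
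many almost horizontal separation lines. Each of them runs through a hyperbolic
component and one of its period doublings. So a set $A$ as in Theorem
\ref{thm:squeezing} can be long only in the horizontal direction. If it is long,
then the argument can be repeated for $z_{n+1}$, $z_{n+2}$, and so on. This forces
the far part of $A$ to lie on parameter rays.

\subsection*{Historical remarks}
The study of exponential parameter space goes back to \cite{BR,EL} and other
papers of the 1980s; see \cite{RS1} for an account. Escaping parameters were
classified in \cite{FS,FRS}, building on \cite{SZ}. The work closest to ours is
\cite{RS1,RS2}. The second of these papers introduces fibers for exponential
maps. It also contains a version of the Squeezing Lemma for connected sets
\cite[Theorem 15]{RS2}, but still has to allow for sets that accumulate along
parameter rays. Benini proved triviality of fibers for Misiurewicz parameters
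\cite{B1}, and rigidity for non-escaping, combinatorially non-recurrent maps
\cite{B2}. Instability was proved under summability and Collet--Eckmann
conditions in \cite{MS,UZ}. We know of no earlier proof of the theorems above.

Several of our ingredients have predecessors. Cutting parameter space along a
hyperbolic component and one of its children, and squeezing between hyperbolic
components, are the methods of \cite[Sections 4 and 6]{RS1}. The criterion for an
attracting cycle in Lemma \ref{lem:return} goes back to \cite{BR,S}. Lemma
\ref{lem:trans} is a quantitative form of Thurston's contraction principle for
quadratic differentials \cite{DH}. That principle was applied to transversality
by Tsujii \cite{T}, Epstein \cite{E}, and Levin, Shen and van Strien \cite{LSS}, and
the push-forward operator of exponential maps was computed in \cite{MS}. Lemma
\ref{lem:winding} adapts the winding estimates for dynamic rays from \cite{FS}.

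\subsection*{Structure of the article}
In Section \ref{sec:precise} we formulate a precise version of the Strong
Squeezing Lemma and deduce Theorems \ref{thm:queer}, \ref{thm:squeezing} and
\ref{thm:rigid} from it. Its proof has three parts: the parameter coordinate
(Section \ref{sec:trans}), the separation lines (Section \ref{sec:lines}), and the
induction (Section \ref{sec:tubes}). Section \ref{sec:further} contains the proofs
of Theorems \ref{thm:ends} and \ref{thm:lc} and describes what remains open.

\subsection*{Some remarks on notation}
We set $F(t)=e^t-1$ and write $D(a,r)$ for an open disk. The letter $C$ denotes
absolute constants, which may change from line to line and do not depend on $M$.
The constant $M\ge1000$ is fixed throughout, and is chosen so large that finitely
many inequalities hold. Most of these are instances of
\begin{equation}\label{eq:M}
 C^n(\log\rho)^C\le\rho^{1/100}\qquad\text{for } n\ge1 \text{ and } \rho\ge M^n/10 .
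\end{equation}
Translation by $2\pi i$ and complex conjugation are symmetries of the parameter
plane, and we use them freely. Results quoted without proof end with $\square$.

\section{A Precise Version of the Strong Squeezing Lemma}\label{sec:precise}

We first collect the known results that we use.

\begin{prop}[Structure of Parameter Space {\cite{BR,EL,RS1,RS2}}]\label{prop:known}
\leavevmode
\begin{enumerate}
\item[(a)] The half-plane $\{\re\kappa<-1\}$ consists of attracting parameters. So
does every line $\{\im\kappa=(2k+1)\pi\}$, except for the parabolic parameter with
real part $1$.
\item[(b)] $\B$ is connected. Parabolic parameters are dense in $\B$, and so is $\Rays$.
\item[(c)] For each hyperbolic component $W$, a conformal map $\Phi_W$ from $W$ onto
the left half-plane extends to a homeomorphism of the closures in the sphere,
with $\Phi_W(\infty)=\infty$.
\item[(d)] Extended fibers are closed and connected. \hfill$\square$
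\end{enumerate}
\end{prop}

For a sequence $\s=s_1s_2\dots$ of integers, put
$t_\s=\limsup_{k}F^{-(k-1)}(2\pi|s_k|)$. There is one parameter ray
$G_\s\colon(t_\s,\infty)\to\C$ for every $\s$ with $t_\s<\infty$. We call $t$ the
\emph{potential} of $G_\s(t)$. Landing and accumulation refer to $t\searrow t_\s$.

\begin{prop}[Parameter Rays {\cite{SZ,FS,FRS}}]\label{prop:rays}
The parameter rays are pairwise disjoint injective curves. Moreover:
\begin{enumerate}
\item[(a)] For fixed $t>t_\s$, we have $\re z_n(G_\s(t))=F^n(t)+o(1)$ as $n\to\infty$.
\item[(b)] For fixed $n$, we have $z_n(G_\s(t))=F^n(t)+2\pi i s_{n+1}+o(1)$ as $t\to\infty$.
\item[(c)] If $t_\s>0$, then $G_\s$ lands at a point of $\C\setminus\Rays$. \hfill$\square$
\end{enumerate}
\end{prop}

\begin{lem}[Recognizing Points on Rays]\label{lem:criterion}
Let $m\ge0$ and $0<a<b$. Suppose that $\re z_{m+j}(\kappa)\ge F^j(b)$ and
$|\im z_{m+j}(\kappa)|\le F^j(a)$ for all $j\ge0$. Then $\kappa\in\Rays$, and its potential
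$t$ satisfies $F^m(t)\ge b$.
\end{lem}
\begin{proof}
The singular value escapes. By \cite[Section 2]{FRS}, it has a unique address $\s$
and potential $t\ge t_\s$ in the dynamical plane, and $\kappa=G_\s(t)$ if $t>t_\s$. The
point $z_k$ then has address $s_{k+1}s_{k+2}\dots$ and potential $F^k(t)$.

By \cite[Lemma 3.2]{RS1}, a point $z$ with $\re\Ek^k(z)\ge F^k(x)$ for all $k\ge0$, where
$x\ge\max(\re\kappa-1,2\pi+6)$, has potential at least $x$. Furthermore, the entries of
its address are the indices $s$ of the strips $|\im z-2\pi s|<\pi$ that its orbit
visits. Applied to $z_{m+j}$ for large $j$, this gives $F^m(t)\ge b$ and
$2\pi|s_{m+j+1}|\le F^j(a)+\pi$. Hence $F^m(t_\s)\le a<b\le F^m(t)$.
\end{proof}

The following notion covers both kinds of sets in Theorem \ref{thm:squeezing}.

\begin{defn}[Uncut Sets]
A set $A\subset\C$ is \emph{uncut} if it is connected, contains no attracting
parameter, and there is a point $c\in\C$ such that no separation line avoiding $c$
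separates two points of $A$.
\end{defn}

\begin{lem}[Properties of Uncut Sets]\label{lem:uncut}
The sets $A$ in Theorem \ref{thm:squeezing} are uncut. The closure in $\C$ of an
uncut set is uncut. Every uncut set lies in $\{\re\kappa\ge-1\}$ and in a horizontal
strip of height $4\pi$.
\end{lem}
\begin{proof}
For a set of the first kind, let $c$ be its parabolic parameter, if there is one.
A separation line that avoids $c$ is then disjoint from $A$.

Now let $A$ be the extended fiber of a non-attracting parameter $c$. It is
connected. A separation line avoiding $c$ leaves $A$ in the closure of the side
containing $c$. A point of a hyperbolic component $W$ is separated from $c$ by the
$\Phi_W$-preimage of the boundary of a suitable horizontal half-strip. So $A$ is
uncut.

The second claim holds because the set of attracting parameters and the two sides
of a separation line are open. The third follows from Proposition
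\ref{prop:known}(a), since at most one of the lines there contains $c$.
\end{proof}

\begin{defn}[Jump Times]
An integer $n\ge1$ is a \emph{jump time} of $\kappa$ if
\[ |z_n|\ge M^n\quad\text{and}\quad |z_n|\ge1000\max_{k<n}|z_k| . \]
It is a \emph{weak jump time} if $|z_n|\ge M^n/10$ and $|z_n|\ge10\max_{k<n}|z_k|$.
\end{defn}

If $z_n/M^n$ is unbounded, then there are infinitely many jump times. Indeed, any
$n\ge1$ at which $|z_n|/M^n$ exceeds $1$ and all of its earlier values is a jump time.

\begin{thm}[Strong Squeezing Lemma, Precise Version]\label{thm:precise}
Let $A$ be uncut.
\begin{enumerate}
\item[(a)] Let $\kappa,\kappa'\in A$ with $\re\kappa\ge M+5$ and $\re\kappa'<\re\kappa-5$. Then
$\kappa\in\Rays$, and its potential is at least $\re\kappa-2$.
\item[(b)] Let $n$ be a jump time of $\kappa_0\in A\setminus\Rays$, and put
$\rho=|z_n(\kappa_0)|$. Then $|z_n|\ge\rho/4$ on $A$, and
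\[ A\setminus\Rays\subset D(\kappa_0,\rho^{-1/2}). \]
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorems \ref{thm:queer} and \ref{thm:squeezing}, using
Theorem \ref{thm:precise}]
Suppose that $\kappa\in A\setminus\Rays$ and that $x=\re\kappa$ exceeds a sufficiently
large universal constant $R_1$. After a translation, $|\im\kappa|\le\pi$. Then
$|z_1|\ge e^x/2$, and $1$ is a jump time. So
$\diam(A\setminus\Rays)\le2\sqrt2\,e^{-x/2}$. If there is no such $\kappa$, then
$A\setminus\Rays$ lies in a rectangle with sides $R_1+1$ and $4\pi$, by Lemma
\ref{lem:uncut}. Thus we can take $R_0=R_1+20$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}, using Theorem \ref{thm:precise}]
The singular orbit is unbounded, so $\kappa$ is not attracting. Apply Theorem
\ref{thm:precise}(b) to the extended fiber of $\kappa$, at each of the infinitely many
jump times. This shows that the fiber is trivial. A queer component is contained
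in the fiber of each of its points, so $\kappa\in\B$.

The parameters in $\B$ for which $z_n/M^n$ is unbounded form a $G_\delta$-set. It
contains $\Rays$, and hence is dense in $\B$. It remains to see that $\Rays$ is meager
in $\B$. It is covered by the countably many closed sets
$\{\kappa\in\B:\re z_n\ge1\text{ for all }n\ge N\}$. These contain no parabolic
parameter, because the singular orbit of such a parameter converges to a cycle
whose real parts add up to zero. So they are nowhere dense in $\B$.
\end{proof}

\section{Transversality at Jump Times}\label{sec:trans}

Let $n$ be a weak jump time of $\kappa$, and put $\rho=|z_n|$. Set
\[ \Lambda:=(\Ek^n)'(\kappa)=\exp(z_0+\dots+z_{n-1})=\prod_{k=1}^n(z_k-\kappa),
\qquad \mu:=\Lambda e^{z_n}. \]
The singular values of $\Ek^n$ are $z_0,\dots,z_{n-1}$. Take a simply connected
domain that contains $z_n$ and none of these points, for example $D(z_n,\rho/2)$. On
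it there is a univalent branch $\varphi$ of $\Ek^{-n}$ with $\varphi(z_n)=\kappa$. We put
\[ p(\lambda):=\Lambda\cdot\bigl(\varphi(z_n+\lambda)-\kappa\bigr),\qquad
g(u):=\Ek^{n+1}(z_n+u)-z_n . \]
Then $p$ is univalent, with $p(0)=0$ and $p'(0)=1$. The \emph{return map} $g$ satisfies
\begin{equation}\label{eq:return}
 g(u)=p^{-1}(\mu e^u)\quad\text{whenever $\mu e^u$ belongs to the range of $p$.}
\end{equation}

\begin{lem}[The Return Map]\label{lem:return}
Let $n$ be a weak jump time of $\kappa$.
\begin{enumerate}
\item[(a)] The points $z_0,\dots,z_n$ are distinct, $1\le|\Lambda|\le(2\rho)^n$, and
$|z_k-\kappa|\ge(2\rho)^{-n}$ for $1\le k\le n$.
\item[(b)] If $|\mu|\le1/10$, then $\kappa$ is attracting. This applies in particular if
$\re z_n\le-\rho^{1/10}$.
\end{enumerate}
\end{lem}
\begin{proof}
A repetition among the $z_k$ would force $z_n\in\{z_0,\dots,z_{n-1}\}$. The map $\Ek$ is
injective on $\varphi(D(z_n,\rho/2))$, so this set contains no disk of radius greater
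than $\pi$. By Koebe's theorem, $|\Lambda|\ge\rho/(8\pi)\ge1$. The other claims in (a)
follow from the product formula for $\Lambda$.

Since $p$ is univalent on the large disk $D(0,\rho/2)$, Koebe's theorems give
$|p^{-1}(\xi)|\le\frac32|\xi|$ for $|\xi|\le1$. If $|\mu|\le1/10$, then $g$ therefore maps
$D(0,1)$ into $D(0,1/2)$, and has an attracting fixed point. The last claim follows
from (a) and \eqref{eq:M}.
\end{proof}

Write $v_k=z_k'(\kappa)$ for the derivative with respect to the parameter. Thus
\begin{equation}\label{eq:v}
 v_0=1,\qquad v_{k+1}-v_0=(z_{k+1}-z_0)\,v_k .
\end{equation}
The next lemma says that $z_n$ moves much faster than all earlier points. No
expansion along the earlier orbit is assumed. We use instead that a quadratic
differential loses mass under push-forward. The loss will come from the disk
$D(z_n,\rho/2)$, most of which is mapped very close to $\kappa$ or very far away.

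\begin{lem}[Transversality]\label{lem:trans}
If $n$ is a weak jump time of $\kappa$, then $v_n\ne0$ and $|v_k|\le\rho^{-9/10}|v_n|$ for all
$k<n$.
\end{lem}
\begin{proof}
Let $Q$ be the space of rational functions
\[ q(z)=\sum_{k=0}^n\frac{c_k}{z-z_k}\quad\text{with}\quad\sum_{k=0}^n c_k=0,
\qquad\text{and put}\quad \ell(q):=\sum_{k=0}^n c_kv_k . \]
We write $\|q\|_Y=\int_Y|q|\,dx\,dy$. With $L=2n\log\rho$, define
\begin{gather*}
 X=\{e^{-L}<|z-\kappa|<4\rho\},\qquad D=D(z_n,\rho/2)\subset X,\\
 S=\Ek^{-1}(X)=\{-L<\re z<\log4\rho\}.
\end{gather*}
The strip $S$ has width at most $2L$. Integrating first in the vertical direction
gives, for $|a|\le\rho$,
\begin{equation}\label{eq:strip}
 \int_{S\cap D(0,2\rho)}\frac{dx\,dy}{|z-a|}\le CL\log\rho,\qquad
 \int_{S\setminus D(0,2\rho)}\frac{dx\,dy}{|z|^2}\le\frac{CL}{\rho}.
\end{equation}

\emph{Step 1: loss of mass.} We claim that every $q\in Q$ satisfies
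\begin{equation}\label{eq:loss}
 \|q\|_S\le\|q\|_X-\tfrac12\|q\|_D .
\end{equation}
Put $m=\|q\|_D$, and write $q=P/\prod_{k=0}^n(z-z_k)$, where $P$ is a polynomial of
degree at most $n-1$. Then $\|P\|_D\le(2\rho)^{n+1}m$. By the mean value property,
$|P|\le C^n\rho^{n-1}m$ on the closed disk of radius $\rho/4$ about $z_n$. Outside that
disk, apply the maximum principle to $P(z)/(z-z_n)^{n-1}$. We obtain
\[ |P(z)|\le C^nm\,(\rho+|z|)^{n-1}\qquad\text{for all } z\in\C . \]

For $|z|\ge\rho/2$ and $k<n$ we have $|z-z_k|\ge\frac45|z|$. Hence
$|q(z)|\le C^nm/(|z|\,|z-z_n|)$ for these $z$. By \eqref{eq:strip} and \eqref{eq:M},
\[ \|q\|_{S\cap\{|z|\ge\rho/2\}}\le C^nm\,\frac{L\log\rho}{\rho}\le\frac m4 . \]
For $|z-\kappa|\le e^{-L}=\rho^{-2n}$, Lemma \ref{lem:return}(a) gives
$\prod_{k\ge1}|z-z_k|\ge2^{-n}|\Lambda|\ge2^{-n}$. Hence
$|q(z)|\le C^nm\rho^{n-1}/|z-\kappa|$ on this disk, and the mass of $q$ there is at most
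$m/4$.

The disjoint sets $S\cap D$ and $S\setminus X$ are covered by the two regions just
considered. So $\|q\|_{S\cap D}+\|q\|_{S\setminus X}\le m/2$. Now \eqref{eq:loss} follows from
\[ \|q\|_S\le\|q\|_X-\|q\|_D+\|q\|_{S\cap D}+\|q\|_{S\setminus X}. \]

\emph{Step 2: push-forward.} Let $q\in Q$ have $c_n=0$. The partial fraction
expansion of the cotangent gives
$\sum_{j\in\Z}q(z+2\pi ij)=\sum_kc_ke^z/(e^z-e^{z_k})$. Therefore
\[ q_*(w):=\sum_{\Ek(z)=w}\frac{q(z)}{\Ek'(z)^2}
 =\sum_{k<n}\frac{c_k}{(w-z_0)(w-z_{k+1})} . \]
So $q_*\in Q$, and \eqref{eq:v} shows that $\ell(q_*)=\ell(q)$. A change of variables
gives $\|q_*\|_X\le\|q\|_S$. Let $N$ be the norm of the functional $\ell$ on the
finite-dimensional space $(Q,\|\cdot\|_X)$. We have shown that
\begin{equation}\label{eq:push}
 |\ell(q)|\le N\|q\|_S\qquad\text{whenever } c_n=0 .
\end{equation}

\emph{Step 3: an extremal differential.} Let $q_k=1/(z-z_k)-1/(z-z_0)$. Then
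$\ell(q_k)=v_k-v_0$, and $\|q_k\|_S\le CL\log\rho$ by \eqref{eq:strip}. Choose $q\in Q$ with
$\|q\|_X=1$ and $|\ell(q)|=N$, and again put $m=\|q\|_D>0$. Integrating the residue
formula over the circles about $z_n$ gives $|c_n|\le m/(\pi\rho)$. Apply
\eqref{eq:push} to $q-c_nq_n$, and then use \eqref{eq:loss}:
\[ N\le N\Bigl(1-\frac m2\Bigr)
 +\frac{m}{\pi\rho}\bigl(CNL\log\rho+|v_n-v_0|\bigr). \]
After cancelling $N$ and dividing by $m$, we find from \eqref{eq:M} that
$N\le|v_n-v_0|/\rho$.

Now \eqref{eq:push}, applied to $q_k$, gives
\[ |v_k-v_0|\le\eps|v_n-v_0|\quad(k<n),\qquad\text{where }\eps=CL\log\rho/\rho . \]
By \eqref{eq:v}, also $|v_{n-1}|\le2|v_n-v_0|/\rho\le\eps|v_n-v_0|$. Hence
$|v_k|\le3\eps|v_n-v_0|$ for all $k<n$. The case $k=0$ shows that
$|v_n-v_0|\le2|v_n|$. So $|v_k|\le6\eps|v_n|\le\rho^{-9/10}|v_n|$. Since $v_0=1$, it follows
that $v_n\ne0$.
\end{proof}

\begin{prop}[The Parameter Coordinate]\label{prop:chi}
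Let $n$ be a jump time of $\kappa_0$. Put $w_0=z_n(\kappa_0)$, $\rho=|w_0|$, and
\[ \Omega=\{|w|>\rho/10\}\setminus\{-tw_0:t>0\}. \]
Then there is a univalent map $\chi\colon\Omega\to\C$ with $\chi(w_0)=\kappa_0$ and
$z_n\circ\chi=\mathrm{id}$. For every $w\in\Omega$, the time $n$ is a weak jump time of
$\chi(w)$, and
\begin{equation}\label{eq:chi}
 |\chi'(w)|\le|w|^{-9/10},\qquad
 |z_k(\chi(w))-z_k(\kappa_0)|\le C|w|^{1/10}\quad(k<n).
\end{equation}
Moreover, $\chi(w)\to\infty$ as $w\to\infty$.
\end{prop}
\begin{proof}
In the coordinate $\log w$, the domain $\Omega$ is a convex half-strip of height $2\pi$.
We continue the local inverse of $z_n$ along the straight segments in this
half-strip that start at $\log w_0$. As long as $n$ remains a weak jump time, Lemma
\ref{lem:trans} gives $|(z_k\circ\chi)'(w)|\le|w|^{-9/10}$ for $k<n$. Integration gives
\eqref{eq:chi}, and hence
\[ |z_k(\chi(w))|\le\rho/1000+C|w|^{1/10}\le|w|/50 . \]
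So the inequalities that define a weak jump time remain strict. Since $\chi'$ is
bounded, $\chi$ has a limit at the end of any interval of continuation. By Lemma
\ref{lem:trans}, $z_n$ is locally invertible at this limit. Thus $\chi$ extends to all
of $\Omega$. It is injective because it is a right inverse of $z_n$. The last claim
holds because $z_n$ is bounded on bounded sets.
\end{proof}

A \emph{tail} is a curve $[0,\infty)\to\C$ that tends to $\infty$ and consists of
attracting parameters. Applying Lemma \ref{lem:return}(b) along $\chi(tw_0)$, $t\ge1$,
we obtain the following.

\begin{cor}[Tails]\label{cor:tail}
Suppose that $n$ is a jump time of $\kappa_0$ and that
$\re z_n(\kappa_0)\le-|z_n(\kappa_0)|^{1/10}$. Then $\kappa_0$ is the starting point of a tail
on which $|z_n|\ge|z_n(\kappa_0)|$. \qed
\end{cor}

\section{Cutting Along Period Doublings}\label{sec:lines}

We now construct separation lines that cross the $w$-plane from left to right. By
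\eqref{eq:return}, the return map resembles $u\mapsto\lambda e^u$, where $\lambda=g(0)$. For
the latter family, the negative real $\lambda$-axis consists of attracting parameters
and one parabolic parameter. Our lines imitate this axis, but we must control
them even when $|\lambda|$ is so large that the resemblance is lost. We begin with two
lemmas.

\begin{lem}[Winding of Pullbacks]\label{lem:winding}
Let $\varphi$ be a branch of $\Ek^{-n}$ with $\varphi(z_n)=\kappa$, defined near the segment
$[z_n,z_n+\lambda]$. Then the argument of $\varphi(z_n+t\lambda)-\kappa$ has total variation at
most $2^n\pi$ on $0<t\le1$.
\end{lem}
\begin{proof}
Let $\gamma$ be a regular real-analytic arc on $[0,1]$, and let $K(\gamma)$ be the total
variation of $\arg\gamma'$. If $a\notin\gamma((0,1])$, then $\arg(\gamma-a)$ has total variation
at most $K(\gamma)+\pi$ on $(0,1]$. Indeed, by Rolle's theorem, the number of zeros of
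$\im(e^{-i\theta}(\gamma-a))$ exceeds that of $\im(e^{-i\theta}\gamma')$ by at most one.
Integrating these two numbers over $\theta\in[0,\pi)$ gives the two variations.

Now put $\gamma_k(t)=\Ek^k(\varphi(z_n+t\lambda))$. Then
$\gamma_k'=\gamma_{k+1}'/(\gamma_{k+1}-\kappa)$, so $K(\gamma_k)\le2K(\gamma_{k+1})+\pi$. Since
$K(\gamma_n)=0$, we get $K(\gamma_0)\le(2^n-1)\pi$. Apply the first paragraph once more, to
$\gamma_0$ and $a=\kappa$.
\end{proof}

\begin{lem}[Period Doubling Persists]\label{lem:doubling}
Let $V=\{\re\lambda<0,\ |\lambda|<200\}$. Let $g_\lambda(u)$ be holomorphic on $V\times\C$, and
sufficiently close to $\lambda e^u$ in the topology of locally uniform convergence.
Then there is a curve in $V$ from $-1/20$ to $-100$ along which $g_\lambda$ has an
attracting cycle, except for one value of $\lambda$, where it has a fixed point of
multiplier $-1$.
\end{lem}
\begin{proof}
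The model $\lambda e^u$ is conjugate to $\Ek$, where $\lambda=e^\kappa$. By Proposition
\ref{prop:known}(a), it has an attracting cycle for all negative $\lambda\ne-e$. At
$\lambda=-e$, the fixed point $u=-1$ has multiplier $-1$, and the second iterate is
\[ -1+x\mapsto-1+x-x^3/6+O(x^4). \]
The multiplier $m$ of this fixed point satisfies $\lambda=me^{-m}$, so it is a local
coordinate near $\lambda=-e$.

For every nearby family, the multiplier $m$ of the corresponding fixed point is
still a local coordinate. The holomorphic function $(g^2(u)-u)/(g(u)-u)$ has two
zeros $u_1,u_2$ near $-1$. They form a $2$-cycle, which merges with the fixed point
when $m=-1$. Its multiplier $\nu(m)=g'(u_1)g'(u_2)$ is symmetric in $u_1$ and $u_2$. So
$\nu$ is holomorphic on a fixed disk about $-1$, depends continuously on the family,
and satisfies $\nu(-1)=1$. The nonzero cubic term above gives the usual expansion
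$\nu=1-2(m^2-1)+o(m+1)$, so $\nu'(-1)=4$.

Hence there is $\delta>0$, uniform for nearby families, such that $|\nu(m)|<1$ for
$m\in[-1-\delta,-1)$. The interval $m\in[-1-\delta,-1+\delta]$ thus gives a curve of the
required type. Its ends are close to the corresponding real points
$\lambda_1<-e<\lambda_2$ for the model. Attracting cycles persist in fixed neighborhoods
of the compact intervals $[-100,\lambda_1]$ and $[\lambda_2,-1/20]$, so we can complete the
curve there.
\end{proof}

\begin{prop}[Horizontal Separation Lines]\label{prop:lines}
In the setting of Proposition \ref{prop:chi}, suppose that $\im w_0\ge\rho/2$, and let
$y\in[2\rho/5,2\rho]$. Then there are two disjoint Jordan arcs $\Gamma$, each with the
following properties.
\begin{enumerate}
\item[(a)] $\Gamma\subset\{|\im w-y|\le|w|^{1/5}\}$, and $\re w$ tends to $-\infty$ and $+\infty$ at
the two ends of $\Gamma$.
\item[(b)] $\chi(\Gamma)$ is a separation line with at most one parabolic parameter.
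\item[(c)] Let $U$ be the component of $\C\setminus\Gamma$ above $\Gamma$. Then
$\overline U\subset\Omega\cap\{|w|\ge\rho/4\}$, and $\chi(U)$ is a component of
$\C\setminus\chi(\Gamma)$.
\end{enumerate}
\end{prop}
\begin{proof}
Since $\arg w_0\in[\pi/6,5\pi/6]$, the domain $\Omega$ contains the closed set
\[ \Omega_1=\{|w|\ge\rho/4,\ -\pi/8\le\arg w\le9\pi/8\}. \]
Put $\omega=e^{3\pi i/4}$ and $J=\rho/20$. Let $\Pi$ be the convex set of points at distance
less than $J$ from the ray $\omega\cdot[0,\infty)$. For $w\in\Omega_1$, the set $w+\Pi$ has
distance at least $|w|\sin(\pi/8)-J>|w|/10$ from the origin. It therefore avoids the
points $z_0,\dots,z_{n-1}$ of the parameter $\chi(w)$. So the map $p=p_w$ of Section
\ref{sec:trans} for this parameter is defined and univalent on $\Pi$. It is obtained
by taking logarithms $n$ times, so it is holomorphic in $(w,\lambda)$. Write
\[ p_w(\lambda)=\lambda\exp H_w(\lambda),\qquad H_w(0)=0 . \]
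By Lemma \ref{lem:winding}, $|\im H_w|\le2^n\pi$. By Koebe's theorem, $H_w(\lambda)$ is bounded
independently of $w$ when $\lambda$ is fixed.

\emph{Step 1: prescribing $g(0)$.} Let
\[ \tau(w)=w+\sum_{k<n}z_k(\chi(w)),\qquad \tau_0=\sum_{k<n}z_k(\kappa_0). \]
The quantity $\mu$ of the parameter $\chi(w)$ is $e^{\tau(w)}$. By \eqref{eq:chi},
$|\tau(w)-w-\tau_0|\le Cn|w|^{1/10}$. Choose $j\in\Z$ with $|2\pi j-\im\tau_0-y|\le2\pi$; there
are at least two choices. For $\lambda\in\Pi^-:=\Pi\cap\{\re\lambda<0\}$, consider
\[ \Theta(w,\lambda)=\tau(w)-H_w(\lambda)-\log\lambda-2\pi ij,
\qquad\text{where } \im\log\lambda\in(\pi/2,3\pi/2). \]
By \eqref{eq:M},
\begin{equation}\label{eq:Theta}
 \bigl|\im\Theta(w,\lambda)-(\im w-y)\bigr|\le|w|^{1/5}\qquad(w\in\Omega_1).
\end{equation}
On $\partial\Omega_1$ we have $\im w-y\le-|w|/3$. So both $\Theta(w,\lambda)$ and $w-iy$ have
negative imaginary part there. For fixed $\lambda$, both are $w(1+o(1))$ as $w\to\infty$.
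By the argument principle, $\Theta(\cdot,\lambda)$ has exactly one zero $w(\lambda)$ in $\Omega_1$,
and this zero is simple. Hence $w(\lambda)$ is holomorphic on $\Pi^-$. By
\eqref{eq:Theta}, it lies in the set described in (a).

For the parameter $\chi(w(\lambda))$ we have $\mu=p(\lambda)$, where $p=p_{w(\lambda)}$. By
\eqref{eq:return}, its return map $g_\lambda$ satisfies
\begin{equation}\label{eq:glambda}
 g_\lambda(u)=p^{-1}\bigl(p(\lambda)e^u\bigr)
\end{equation}
wherever the right side is defined. In particular,
$\lambda=g_\lambda(0)=z_{2n+1}-z_n$. So $w(\lambda)$ determines $\lambda$, and then also $j$.

\emph{Step 2: attracting cycles.} For $\lambda\in[-1/20,0)$ we have
$|\mu|=|p(\lambda)|\le1/10$. So the parameter is attracting by Lemma \ref{lem:return}(b).

Next, $p$ is univalent on $D(0,J)$, and $J\ge M/20$. For large $M$, Koebe's theorem and
\eqref{eq:glambda} show that Lemma \ref{lem:doubling} applies to $g_\lambda$. This gives a
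curve from $-1/20$ to $-100$.

Finally, let $\lambda=-100+t\omega$ with $t\ge0$. Put $r=|\lambda|\ge100$, so that
$\re\lambda\le-r/\sqrt2$. Every point of $[0,\lambda]$ is the center of a disk of radius $J/2$
in $\Pi$. Hence $|p''/p'|\le8/J\le1/100$ on this segment, and
\[ |p'(\lambda)|\ge e^{-r/100},\qquad|p(\lambda)|\le re^{r/100}. \]
If $|u|\le e^{-r/10}$, then
\[ |p(\lambda)e^u-p(\lambda)|\le2re^{-9r/100}<\tfrac14|p'(\lambda)| . \]
By Koebe's theorem and \eqref{eq:glambda}, it follows that $g_\lambda(u)\in D(\lambda,1)$. For
$u'\in D(\lambda,1)$ we have $|p(\lambda)e^{u'}|\le e^{-r/2}$, and hence
$|g_\lambda(u')|\le2e^{-r/2}$. So $g_\lambda^2$ maps $D(0,e^{-r/10})$ into the concentric disk
of half the radius, and the parameter is attracting.

\emph{Step 3: the line.} Joining the three curves of Step 2 and removing loops, we
obtain a Jordan arc in $\Pi^-$ from $0$ to $\infty$. Let $\Gamma$ be its image under
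$\lambda\mapsto w(\lambda)$. By the end of Step 1, $\Gamma$ is a Jordan arc, and different choices
of $j$ give disjoint arcs.

Along $\Gamma$ we have $\re w=\log|p(\lambda)|-\log|\Lambda|$. As $\lambda\to0$, this tends to $-\infty$,
because $|\Lambda|\ge1$. As $\lambda\to\infty$, we have $w\to\infty$, because $\lambda=z_{2n+1}-z_n$ is an
entire function of the parameter. Also $|p(\lambda)|\ge J/4\ge1$ for $|\lambda|\ge J$, by
univalence and Koebe's theorem. So $\re w\ge-n\log(2|w|)$. Together with the bound on
$\im w$, this gives $\re w\to+\infty$. We have proved (a) and (b).

By (a), $\overline U\subset\{\im w\ge y-|w|^{1/5}\}\subset\Omega_1$. The map $\chi$ is univalent
near $\overline U$ and tends to $\infty$ at $\infty$. So $\chi(U)$ is a domain whose boundary in
$\C$ is $\chi(\Gamma)$. This proves (c).
\end{proof}

\begin{cor}[Confinement]\label{cor:confine}
In the setting of Proposition \ref{prop:chi}, suppose that $|\im w_0|\ge\rho/2$.
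\begin{enumerate}
\item[(a)] There are two disjoint separation lines in $\{|z_n|\ge\rho/4\}$, each with at
most one parabolic parameter, which both separate $\kappa_0$ from every parameter with
$|z_n|<\rho/4$.
\item[(b)] If $A$ is uncut and contains $\kappa_0$, then every point of $A$ has the form
$\chi(w)$, where $|w|\ge\rho/4$ and $|\im(w-w_0)|\le4|w|^{1/5}$.
\end{enumerate}
\end{cor}
\begin{proof}
By symmetry, assume that $\im w_0>0$. Apply Proposition \ref{prop:lines} with
$y_\pm=\im w_0\pm2\rho^{1/5}$. This gives arcs $\Gamma_\pm$ and domains $U_\pm$, with
$w_0\in U_-\setminus\overline{U_+}$. The two choices of $\Gamma_-$ prove (a).

For (b), choose $\Gamma_\pm$ so that $\chi(\Gamma_\pm)$ avoids the point $c$ from the definition
of an uncut set. Then $A\subset\chi(\overline{U_-})\setminus\chi(U_+)$. So each point of $A$ is
$\chi(w)$ with $|w|\ge\rho/4$ and
\[ |\im(w-w_0)|\le2\rho^{1/5}+|w|^{1/5}\le4|w|^{1/5}. \qedhere \]
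\end{proof}

\section{Squeezing Along Tubes}\label{sec:tubes}

It remains to control the horizontal direction. If $\re z_n$ varies by a definite
amount on a connected set, then $|z_{n+1}|$ varies by a definite factor. By Corollary
\ref{cor:confine}, this cannot be caused by the imaginary part of $z_{n+1}$. So
$\re z_{n+1}$ varies as well, and we can continue. The following definition provides
the setting for this induction.

\begin{defn}[Tubes]
A closed set $K\subset\C$ is a \emph{tube} of \emph{level} $n\ge0$ and \emph{threshold}
$T\ge M^{(n+1)/10}$ if
\begin{enumerate}
\item[(T1)] on $K$, we have $\re z_n\ge T$ and $|z_k|\le(\re z_n)^{10}$ for all $k\le n$;
\item[(T2)] at every point of $\partial K$, either $\re z_n=T$ or $\im z_n\in\pi+2\pi\Z$.
\end{enumerate}
\end{defn}

For $s\in\Z$, put $\Sigma(T,s)=\{\re w\ge T,\ |\im w-2\pi s|\le\pi\}$. For $T\ge M$, the set
$\Sigma(T,0)$ is itself a tube of level $0$. In the setting of Proposition
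\ref{prop:chi}, we call $\Sigma=\Sigma(T,s)$ \emph{admissible} if $\Sigma\subset\Omega$ and
$\re w\ge|w|^{1/4}$ on $\Sigma$. Then $\chi(\Sigma)$ is a tube of level $n$ and threshold $T$.

\begin{lem}[The Next Level]\label{lem:next}
Let $K$ be a tube of level $n$ and threshold $T$.
\begin{enumerate}
\item[(a)] For every $\kappa\in K$, the time $n+1$ is a jump time, and
$\frac12e^{\re z_n}\le|z_{n+1}|\le2e^{\re z_n}$.
\item[(b)] If $\kappa\in K$ and $\im z_n\in\pi+2\pi\Z$, then $\kappa$ starts a tail on which
$|z_{n+1}|\ge e^T/2$.
\item[(c)] If $t\ge10e^T$ and $2\pi|s|\le t+\pi$, then
$K'=\{\kappa\in K:z_{n+1}\in\Sigma(t,s)\}$ is a tube of level $n+1$ and threshold $t$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $x=\re z_n$. By (T1), the numbers $M^{n+1}$ and $|z_0|,\dots,|z_n|$ are at most
$x^{10}\le e^x/2000$. This proves (a). In case (b), we have $z_{n+1}=\kappa-e^x$, so
$\re z_{n+1}\le-|z_{n+1}|/2$ and Corollary \ref{cor:tail} applies.

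For (c), note that $t\ge T^2\ge M^{(n+2)/10}$, and that $|z_k|\le|z_{n+1}|\le2\re z_{n+1}$ on
$K'$ for $k\le n$. This gives (T1). On $\partial K$, either $|z_{n+1}|\le2e^T<t$ or
$\re z_{n+1}<0$. So $K'\cap\partial K=\emptyset$, and (T2) follows.
\end{proof}

Given a tube $K$ of level $n$ and threshold $T$, we define
\begin{gather*}
 T_n=T,\qquad T_{k+1}=10e^{T_k},\\
 \HH=\{\kappa:|z_{k+1}(\kappa)|\ge e^{T_k}/2\text{ for some }k\ge n\}.
\end{gather*}
For later use we note that
\begin{equation}\label{eq:H}
 \re z_n(\kappa)\le T-3\ \text{ and }\ |\kappa|\le T\quad\Longrightarrow\quad\kappa\notin\HH .
\end{equation}
Indeed, by induction, $|z_{k+1}|\le e^{T_k-3}+T<e^{T_k}/2\le T_{k+1}-3$ for all $k\ge n$.

\begin{prop}[Squeezing in a Tube]\label{prop:tube}
Let $K$ be a tube of level $n$ and threshold $T$. Let $A$ be a connected set with
$A\not\subset K$, and let $\kappa_1\in A\cap K$ satisfy $\re z_n(\kappa_1)\ge T+5$. Then at least
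one of the following holds.
\begin{enumerate}
\item[(i)] $\kappa_1\in\Rays$, and its potential $t$ satisfies $F^n(t)\ge\re z_n(\kappa_1)-2$.
\item[(ii)] $A$ meets a tail contained in $\HH$.
\item[(iii)] There are two disjoint separation lines in $\HH$, each with at most one
parabolic parameter, and each separating two points of $A$.
\end{enumerate}
In particular, (i) holds if $A$ is uncut, and (ii) holds if $A\cap\B=\emptyset$.
\end{prop}
\begin{proof}
Suppose that (ii) and (iii) fail. We shall use the following observation twice.
Let $K^*\subset K$ be a tube of level $k\ge n$ and threshold $T^*\ge T_k$ that meets $A$.
Then $A$ meets $\partial K^*$, because $A$ is connected. By Lemma \ref{lem:next}(b) and the
failure of (ii), $A\cap K^*$ contains a point with $\re z_k=T^*$.

Write $z_k(\kappa_1)=x_k+iy_k$. We construct tubes $K=K_n\supset K_{n+1}\supset\dots$ that
contain $\kappa_1$, such that $K_k$ has level $k$ and threshold $T_k$, and $x_k\ge T_k+5$.
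Suppose that $K_k$ has been found. By the observation and Lemma \ref{lem:next}(a),
there is $\kappa^*\in A$ with
\[ |z_{k+1}(\kappa^*)|\le2e^{T_k}=T_{k+1}/5,\qquad\text{whereas}\qquad
|z_{k+1}(\kappa_1)|\ge\tfrac12e^{x_k}>7T_{k+1}. \]
Also $x_{k+1}>-|z_{k+1}(\kappa_1)|^{1/10}$, by Corollary \ref{cor:tail} and the failure of
(ii).

We claim that $|y_{k+1}|\le T_{k+1}$. Suppose not. If $x_{k+1}\le|y_{k+1}|$, put
$\kappa'=\kappa_1$. Otherwise, Lemma \ref{lem:next}(c) gives a tube in $K_k$ of level $k+1$ and
threshold $|y_{k+1}|$ that contains $\kappa_1$. The observation then gives
$\kappa'\in A\cap K_k$ with
\[ \re z_{k+1}(\kappa')=|y_{k+1}|,\qquad|\im z_{k+1}(\kappa')-y_{k+1}|\le2\pi . \]
In both cases $k+1$ is a jump time of $\kappa'$. The number $\rho'=|z_{k+1}(\kappa')|$ satisfies
$\rho'>T_{k+1}$ and $|\im z_{k+1}(\kappa')|\ge\rho'/2$. So Corollary \ref{cor:confine}(a) gives
two disjoint separation lines in $\HH$ that separate $\kappa'$ from $\kappa^*$. This is
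alternative (iii), a contradiction. The claim is proved.

It follows that $x_{k+1}\ge\frac67|z_{k+1}(\kappa_1)|$. Hence $x_{k+1}\ge6T_{k+1}$ and
$x_{k+1}\ge e^{x_k}/4$. Lemma \ref{lem:next}(c), with $t=T_{k+1}$, now provides $K_{k+1}$.

For all $k\ge n$, we thus have
\[ x_{k+1}-2\ge F(x_k-2),\qquad|y_{k+1}|\le T_{k+1},\qquad T_{k+1}+3<F(T_k+3). \]
So Lemma \ref{lem:criterion} applies with $m=n+1$, $a=T_{n+1}+3$ and $b=F(x_n-2)$. Note
that $b\ge F(T+3)>a$. This proves (i).

If $A$ is uncut, then (ii) and (iii) are impossible. If $A\cap\B=\emptyset$, then (i) is
impossible. In that case a line as in (iii) meets $A$ at an attracting parameter,
and one of its two halves is a tail. So (iii) implies (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:precise}]
For (a), translate so that $|\im\kappa|\le\pi$. Then apply Proposition \ref{prop:tube} to
the tube $\Sigma(\re\kappa-5,0)$ of level $0$.

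For (b), let $w_0$, $\Omega$ and $\chi$ be as in Proposition \ref{prop:chi}. Proposition
\ref{prop:tube} has the following consequence.
\begin{quote}
$(*)$ If $\chi(w_1)\in A\setminus\Rays$, and $\Sigma=\Sigma(\re w_1-5,s)$ is admissible and
contains $w_1$, then $A\subset\chi(\Sigma)$.
\end{quote}
If $\re w_1\ge2|w_1|^{1/4}$, then the inequality $\re w\ge|w|^{1/4}$ holds on such a
half-strip. For admissibility it then suffices to check that $\Sigma\subset\Omega$.

\emph{Case 1: $\re w_0\ge2\rho^{1/4}$.} Choose $s$ so that $\Sigma=\Sigma(\re w_0-5,s)$ contains
$w_0$. This half-strip lies in the right half-plane, and $|w|\ge\rho-12$ on it. So it is
admissible, and $A\subset\chi(\Sigma)$ by $(*)$. In particular, $|z_n|\ge\rho/4$ on $A$.

Let $\chi(w_1)\in A\setminus\Rays$. If $\re w_1>\re w_0+5$, then $\Sigma(\re w_1-5,s)\subset\Sigma$ is
admissible and does not contain $w_0$. This contradicts $(*)$. Hence
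$|w_1-w_0|\le12$.

\emph{Case 2: $\re w_0<2\rho^{1/4}$.} By Lemma \ref{lem:return}(b), $\re w_0>-\rho^{1/10}$. So
$w_0$ is nearly purely imaginary, and we may assume that $\im w_0>0$. By Corollary
\ref{cor:confine}(b) and Lemma \ref{lem:return}(b), every point of $A$ has the form
$\chi(w_1)$, with
\[ |w_1|\ge\rho/4,\qquad|\im(w_1-w_0)|\le4|w_1|^{1/5},\qquad\re w_1>-|w_1|^{1/10}. \]
Let this point belong to $A\setminus\Rays$, and suppose that $\re w_1\ge4|w_1|^{1/4}$. On a
half-strip $\Sigma(\re w_1-5,s)$ containing $w_1$, we have $|w|\ge\rho/8$ and
$-\pi/4\le\arg w\le\pi/2$. So it lies in $\Omega$ and is admissible. It does not contain
$w_0$, because $4(\rho/4)^{1/4}-5>2\rho^{1/4}$. This contradicts $(*)$. Hence
$|w_1-w_0|\le C|w_1|^{1/4}$, which implies $|w_1-w_0|\le C\rho^{1/4}$.

In both cases, \eqref{eq:chi} gives
$|\chi(w_1)-\kappa_0|\le C\rho^{1/4-9/10}<\rho^{-1/2}$.
\end{proof}

This completes the proofs of Theorems \ref{thm:queer}, \ref{thm:squeezing} and
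\ref{thm:rigid}.

\section{Further Results}\label{sec:further}

\subsection*{Fibers and the ends of parameter rays}
Parameter rays are connected and avoid all separation lines. So each ray is
uncut, and an extended fiber contains every ray that it meets. By Proposition
\ref{prop:rays}(a), a point of $\Rays$ with potential $t$ satisfies
\begin{equation}\label{eq:modulus}
 |z_n|=|e^{z_{n-1}}+\kappa|=(1+o(1))F^n(t)\qquad(n\to\infty).
\end{equation}

\begin{lem}[Tubes Around Points of Rays]\label{lem:raytube}
Let $\kappa^*\in\Rays$ have potential $t^*$.
\begin{enumerate}
\item[(a)] For every large $n$, there is a tube $K$ of level $n$ and threshold
$T=F^n(t^*)-6$, and a neighborhood $U\subset K$ of $\kappa^*$ on which $\re z_n>T+5$.
\item[(b)] Let $A$ be an uncut set that contains the ray through $\kappa^*$. Then there
is $t_0>0$ such that all points of $A$ sufficiently close to $\kappa^*$ belong to $\Rays$
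and have potential at least $t_0$.
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{eq:modulus} and Proposition \ref{prop:rays}(a), every large $n$ is a jump
time of $\kappa^*$, and a half-strip $\Sigma(T,s)$ containing $z_n(\kappa^*)$ is admissible. Let
$K$ be its image under $\chi$. Since $\kappa^*$ is not attracting, it is an interior point
of $K$, by Lemma \ref{lem:next}(b). This proves (a).

For (b), fix a point of lower potential on the same ray. For large $n$ it satisfies
$\re z_n<T$, so $A\not\subset K$. Fix such an $n$, and apply Proposition \ref{prop:tube} to
the points of $A\cap U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ends}]
Attracting parameters have trivial fibers. Let $Y$ be the extended fiber of a
non-attracting parameter. Then $Y$ is closed, and $Y\cap\Rays$ is open in $Y$ by Lemma
\ref{lem:raytube}(b). So $Y\setminus\Rays$ is closed. It is bounded by Theorem
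\ref{thm:squeezing}.

Now consider a ray $G_\s$, and fix a point $\kappa'$ on it. By Theorem
\ref{thm:precise}(a),
\[ \re G_\s(t)\le\max\{M+5,\ \re\kappa'+5,\ t+2\}\qquad\text{for all } t>t_\s . \]
Together with Lemma \ref{lem:uncut}, this shows that $G_\s$ is bounded as
$t\searrow t_\s$.

Suppose that $G_\s$ accumulates at a point $\kappa^*$ of a ray $G$, which may be $G_\s$
itself. Then $t_\s=0$ by Proposition \ref{prop:rays}(c). The union of the two rays is
connected, and hence uncut. It contains points of arbitrarily small potential
arbitrarily close to $\kappa^*$. This contradicts Lemma \ref{lem:raytube}(b).
\end{proof}

\subsection*{Landing of parameter rays}
We now prove the two statements about rays in Theorem \ref{thm:lc}. No separation
line separates two accumulation points of the same ray. By Theorem
\ref{thm:ends}, the accumulation set is therefore contained in the fiber of each of
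its points. If this fiber is trivial, then the ray lands. The last assertion of
Theorem \ref{thm:lc} now follows from Theorem \ref{thm:rigid} and the next lemma.

\begin{lem}[Addresses and Singular Orbits]
Suppose that $G_\s$ has an accumulation point $\kappa^*$ for which $z_n(\kappa^*)/M^n$ is
bounded. Then $s_n/M^n$ is bounded.
\end{lem}
\begin{proof}
The closure $A$ of the ray in $\C$ is uncut. Choose $B\ge M$ such that
$|z_n(\kappa^*)|\le BM^n$ for all $n$. By Lemma \ref{lem:uncut}, we can also arrange that
$\re\kappa\ge|\kappa|/2$ for all $\kappa\in A$ with $|\kappa|\ge10B$.

Let $\kappa\in A$, and suppose that $k$ is the first time at which $|z_k|\ge10BM^k$. We
claim that every $n\ge k$ has the following properties:
\[ |z_n|\ge10BM^n,\qquad\text{$n$ is zero or a jump time},\qquad\re z_n\ge|z_n|/2 . \]
The first two hold for $n=k$, by minimality. They imply the third. For $n=0$, this
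follows from the choice of $B$. For $n\ge1$, Corollary \ref{cor:confine}(b) and the
bound on $z_n(\kappa^*)$ give $|\im z_n|<|z_n|/2$, and Lemma \ref{lem:return}(b) gives the
sign of the real part. Finally, the three properties for $n$ imply
$|z_{n+1}|\ge\frac12e^{|z_n|/2}\ge M|z_n|$, and hence the first two for $n+1$. This proves
the claim.

In particular, if $\kappa\in A$ and $|z_n|\ge10BM^n$, then $\re z_{n+1}>0$ and
$|\kappa|<e^{\re z_n}$. So $\im z_n\notin\pi+2\pi\Z$. Now follow the ray from $t=\infty$ down to
the first potential at which $|z_n|=10BM^n$; this exists because the ray accumulates
at $\kappa^*$. By Proposition \ref{prop:rays}(b), we have $|\im z_n-2\pi s_{n+1}|<\pi$
throughout. Hence $2\pi|s_{n+1}|\le10BM^n+\pi$.
\end{proof}

\subsection*{Local connectivity}
Let $\kappa_0\in\B\setminus\Rays$ have a trivial fiber, and write $D_r=D(\kappa_0,r)$. Local
connectivity at $\kappa_0$ could fail only if stable components folded back on
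themselves near $\kappa_0$. The next lemma excludes such folds.

\begin{lem}[No Folds]\label{lem:folds}
For every $\eps>0$ there is $\delta\in(0,\eps)$ with the following property. Every arc in
$\overline{D_\eps}\setminus\B$ from $\partial D_\eps$ to $\partial D_\delta$ meets a tail that is
disjoint from $\overline{D_\delta}$.
\end{lem}
\begin{proof}
Otherwise, there are counterexamples $\alpha_j$ for a sequence $\delta_j\to0$. We may
assume that they converge in the Hausdorff metric, to a continuum $Z$ that joins
$\kappa_0$ to $\partial D_\eps$. It suffices to show that, for infinitely many $j$, the arc
$\alpha_j$ meets a tail that avoids a fixed neighborhood of $\kappa_0$.

First suppose that infinitely many $\alpha_j$ lie in one hyperbolic component $W$. Then
$\kappa_0\in\partial W$. By Proposition \ref{prop:known}(c), the $\Phi_W$-images of the outer
endpoints of these arcs stay a definite distance away from the purely imaginary
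point $\Phi_W(\kappa_0)$. So do the horizontal half-lines that run to the left from these
images. Their preimages are the required tails.

Now suppose that each hyperbolic component contains only finitely many $\alpha_j$. A
separation line meets only finitely many stable components, all of them
hyperbolic. So it is disjoint from $\alpha_j$ for large $j$. It follows that $Z$ lies in
the extended fiber $Y$ of $\kappa_0$. Since the fiber is trivial, $Z$ contains a point
$\kappa^*\in\Rays$. Let $t^*$ be its potential.

We claim that $\re z_n(\kappa_0)<F^n(t^*)-9$ for infinitely many $n$. Otherwise, $\kappa_0$ has
infinitely many jump times. At all large ones, Theorem \ref{thm:precise}(b) gives
$|z_n|\ge(F^n(t^*)-9)/4$ on $Y$. But $Y$ contains the entire ray through $\kappa^*$, and by
\eqref{eq:modulus} its points of potential less than $t^*$ violate this inequality.

Fix a large $n$ as in the claim, and let $K$, $T$ and $U$ be as in Lemma
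\ref{lem:raytube}(a). In a neighborhood of $\kappa_0$, we have $\re z_n<T-3$ and $|\kappa|<T$.
This neighborhood is disjoint from $K$, and also from $\HH$ by \eqref{eq:H}. For large
$j$, the arc $\alpha_j$ meets both this neighborhood and $U$. By Proposition
\ref{prop:tube}, it meets a tail in $\HH$, as required.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:lc}]
Given $\eps>0$, let $\delta$ be as in Lemma \ref{lem:folds}. We show that $\B\cap D_\delta$
lies in a single component of the compact set $\B\cap\overline{D_\eps}$. This component
is then a connected neighborhood of $\kappa_0$ in $\B$.

Suppose that $a,b\in\B\cap D_\delta$ lie in different components. Then some polygonal
Jordan curve that avoids $\B\cap\overline{D_\eps}$ separates $a$ from $b$. We may assume
that it is transverse to $\partial D_\eps$ and to the segment $I=[a,b]$. It crosses $I$ an
odd number of times. Since $\B$ is connected, the curve is not contained in $D_\eps$.
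So its intersection with $\overline{D_\eps}$ includes an arc $\gamma$, with both ends on
$\partial D_\eps$, that crosses $I$ an odd number of times.

Apply Lemma \ref{lem:folds} to the two subarcs of $\gamma$ that run from its ends to
their first points on $\partial D_\delta$. This allows us to replace the two ends of $\gamma$ by
tails that avoid $I$. The result is a curve in $\C\setminus\B$ that tends to $\infty$ in
both directions and crosses $I$ an odd number of times. Such a curve separates $a$
from $b$, which contradicts the connectivity of $\B$.

So $\B$ is locally connected at $\kappa_0$. By Theorem \ref{thm:rigid}, this applies to a
residual subset of $\B$.
\end{proof}

\subsection*{The remaining parameters}
We have not proved that all fibers are trivial, nor that queer components do not
exist. Our results reduce both questions to parameters with $z_n=O(M^n)$, whose
fibers are compact sets of universally bounded diameter. Such a parameter need not
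have any jump times, and our method then says nothing more about it.

Theorem \ref{thm:lc} does show what triviality of all fibers would imply: every
parameter ray would land, and $\B$ would be locally connected precisely at the
points of $\B\setminus\Rays$. Both statements were raised as possibilities in
\cite[Sections 2 and 3]{RS2}.

\end{document}
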